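\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\SI}{\Sigma_{\mathrm{I}}}
\newcommand{\SII}{\Sigma_{\math r{II}}}
\renewcommand{\SII}{\Sigma_{\mathrm{II}}}

\title{\bf Character Sums over Shifted Primes below the Square Root of the Modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\chi$ be a primitive character modulo $q$, and let $P_1$ be the largest
prime factor of $q$. We prove a power saving for
$$\sum_{n\le N}\Lambda(n)\chi(n+a),$$
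uniformly in $a$ coprime to $q$, as soon as
$N\ge q^{\varepsilon}\max\{q^{15/32},P_1^{1/6}q^{1/3}\}$. This passes
Karatsuba's exponent $1/2$ for every modulus without a prime factor of size
$q^{1-o(1)}$. For sufficiently smooth moduli the range is $N\ge q^{\varepsilon}$.
\end{abstract}

\section{Introduction}

Throughout, $\chi$ is a primitive Dirichlet character of modulus $q\ge3$ and
$a$ is an integer with $(a,q)=1$. Writing $\Lambda$ for the von Mangoldt
function, we consider
$$S_a(q;N)=\sum_{n\le N}\Lambda(n)\chi(n+a),$$
and ask how small $N$ may be if there is to be cancellation uniformly in $\chi$
and $a$.

For prime $q$ the best known range is $N\ge q^{1/2+\varepsilon}$, due to
Karatsuba~\cite{Kar}. For arbitrary $q$, Rakhmonov~\cite{Rakh1} obtained the
range $N\ge q^{1+\varepsilon}$, and Friedlander, Gong and
Shparlinski~\cite{FGS} lowered the exponent to $8/9$. Kerr~\cite{Kerr1} proved
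\begin{equation}\label{eq:kerr}
|S_a(q;N)|\le\left(Nq^{-1/24}+q^{5/42}N^{6/7}\right)q^{o(1)},\qquad N\le q,
\end{equation}
which gives the exponent $5/6$ (see also~\cite{Rakh2}), and he later reached
$3/4$ in~\cite{Kerr2}. For cube-free $q$, Rakhmonov and
Mirzorakhimov~\cite{RM} and Rakhmonov~\cite{Rakh3} gave nontrivial estimates
in Karatsuba's range. When the shift is fixed, a recent preprint of
Hughes~\cite{Hug} treats general multiplicative functions at shifted primes.
There the saving is a power of $\log N$ and the constants depend on $a$.

We show that the exponent $1/2$ can be passed, with a power saving and for all
shifts, unless $q$ is essentially a prime. Let $P_1\ge P_2$ be the two largest
prime factors of $q$, counted with multiplicity, with $P_2=1$ if $q$ is prime.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is $\delta=\delta(\varepsilon)>0$ such that
\begin{equation}\label{eq:main}
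S_a(q;N)\ll_\varepsilon Nq^{-\delta}
\end{equation}
whenever
$$q^{\varepsilon}\max\left\{q^{15/32},\,P_1^{1/6}q^{1/3}\right\}\le N\le q.$$
If $q$ is cube-free, then $P_1^{1/6}q^{1/3}$ may be replaced by $(P_1q)^{1/4}$.
\end{theorem}

Thus the exponent $15/32$ is admissible for every $q$ with $P_1\le q^{13/16}$.
This includes all proper prime powers and all products of two primes of
comparable size. More generally, if $P_1\le q^{1-\gamma}$ with
$0<\gamma\le3/16$, then the exponent $1/2-\gamma/6$ is admissible.

For many moduli the range is much wider. Put
$$Q=\max\{P_1^{1/2},P_2\}.$$
Let $P_*$ be the largest prime whose cube divides $q$, with $P_*=1$ if $q$ is
cube-free. Let $q_y$ be the largest divisor of $q$ composed of primes greater
than $y$.

\begin{theorem}\label{thm:second}
The bound~\eqref{eq:main} holds, with $\delta=\delta(\varepsilon)>0$, if for
some $y\ge P_*$
$$q^{\varepsilon}\max\left\{yQ,\,(yQ)^{1/2}q_y^{1/4}\right\}\le N\le q.$$
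In particular, taking $y=P_2$, it holds for $P_2Qq^{\varepsilon}\le N\le q$.
\end{theorem}

For example, if $P_1\le q^{\varepsilon}$ then there is a power saving for
$N\ge q^{3\varepsilon}$, whatever the exponents in the factorisation of $q$.

We have not been able to pass the exponent $1/2$ for prime $q$, where both
theorems give only Karatsuba's range. Also, our $\delta$ is effective but very
small, so~\eqref{eq:kerr} remains stronger for $N$ close to $q$.

As in~\cite{FGS,Kerr1}, Vaughan's identity reduces the problem to linear and
bilinear sums. We estimate the linear sums by Burgess's method on average over
the outer variable (Lemma~\ref{lem:amplify}), and the bilinear sums by van der
Corput's method (Lemma~\ref{lem:IIa}). This proves Theorem~\ref{thm:second}.
It gives nothing below $q^{1/2}$ when $q$ is close to $p^2$, $p^3$, $p^4$ or a
product of two primes of the same size. Burgess's sixth moment deals with
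$p^4$. The other cases need two new ideas.

The first (Lemma~\ref{lem:IIb}) starts from the fact that the functions
$$n\mapsto\chi(k_1n+a)\overline\chi(k_2n+a)$$
all come from a single function by affine substitutions whose slopes are
rational numbers of small height. We can therefore remove a prime from the
modulus for all pairs $(k_1,k_2)$ at once, even when the sum over $n$ is
shorter than that prime. The second (Lemma~\ref{lem:degenerate}) is a bound for
the frequency of degenerate stationary points in Burgess's complete sums
modulo $p^3$. It allows us to use high moments for that modulus.

\section{Preliminaries}\label{sec:prelim}

We may assume that $\varepsilon\le1/10$, that $N\le q$ and that $q$ is large.
We fix
$$\eta=\varepsilon/100.$$
Implied constants and $o(1)$ terms depend only on $\varepsilon$. The letter
$\delta$ denotes a positive number depending only on $\varepsilon$, not always
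the same. Intervals are intervals of integers, and $\E$ denotes an average over
a finite set. We write
$$e_m(x)=e^{2\pi ix/m},\qquad \partial_h\Phi(v)=\Phi(v+h)\overline{\Phi(v)},
\qquad \partial_{\bh}=\partial_{h_1}\cdots\partial_{h_s}.$$
For $m\mid q$ we write $\chi=\chi_m\chi_m'$, where $\chi_m$ is the product of
the components of $\chi$ at the primes dividing $m$.

For $1\le L\le N$ and $D=N/L$, let
$$\SI(L)=\sum_{\substack{D\le d<2D\\(d,q)=1}}\ \max_{I\subseteq[1,L]}
\Biggl|\sum_{\substack{n\in I\\(n,q)=1}}\chi(dn+a)\Biggr|,$$
where $I$ runs over intervals. For $1\le K\le N$ and $M=N/K$, let $\SII(K)$ be
the largest absolute value of a sum
\begin{equation}\label{eq:W}
W=\sum_{\substack{K\le k<2K\\(k,q)=1}}\beta_k\sum_{n\in I_k}\alpha_n\chi(kn+a),
\end{equation}
where $|\alpha_n|,|\beta_k|\le1$ and the $I_k\subseteq[1,M]$ are intervals.

\begin{lemma}\label{lem:vaughan}
For $1<K_0\le K_1<N$ we have
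$$|S_a(q;N)|\le\Bigl(K_0+\max_{K_1/K_0\le L\le N}\SI(L)
+\max_{K_0\le K\le K_1}\SII(K)\Bigr)q^{o(1)}.$$
\end{lemma}

\begin{proof}
The terms with $(n,q)>1$ contribute $O(\log^2q)$. To the others apply Vaughan's
identity (see~\cite[Section~13.4]{IK}), truncating $\Lambda$ at $K_0$ and $\mu$
at $N/K_1$. The linear sums have outer variable at most $NK_0/K_1$. In the
bilinear sum, the variable weighted by $\Lambda$ lies in $(K_0,K_1]$. Now
divide these ranges dyadically.
\end{proof}

Let $p$ be prime. We call $\Phi:\F_p\to\mathbb{C}$ a \emph{Weil function} if
$|\Phi|\le1$ and
$$\Phi(v)=\psi(f(v))\,e_p(g(v))$$
for all but $O(1)$ values of $v$, where $\psi$ is a character modulo $p$, the
rational functions $f\ne0$ and $g$ have degree $O(1)$, and there is at least one
\emph{singular point}. By this we mean a point of $\overline{\F}_p$ which is
a pole of $g$, or at which the order of $f$ is not divisible by the order of
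$\psi$. Invertible affine substitutions preserve this class of functions.

\begin{lemma}\label{lem:weil}
Let $\Phi$ be a Weil function modulo a sufficiently large prime $p$. Then
$$\sum_{v\in\F_p}\Phi(v)e_p(bv)\ll p^{1/2}$$
for all $b$. If $p\nmid h$, then $\partial_h\Phi$ is also a Weil function.
\end{lemma}

\begin{proof}
The first claim is Weil's bound for mixed sums; see~\cite{CP}. If the pair
$f(X+h)/f(X)$, $g(X+h)-g(X)$ had no singular point, then the singular set of
$\Phi$ would be invariant under translation by $h$. It would then have at least
$p$ elements, which is impossible.
\end{proof}

\begin{lemma}\label{lem:roots}
Let $G$ be an integer polynomial of degree $O(1)$ in $O(1)$ variables, whose
coefficients have greatest common divisor $c$. For $m\le q$, the proportion of
points modulo $m$ at which $G\equiv0\pmod m$ is at most
$(m/(c,m))^{-\delta}q^{o(1)}$.
\end{lemma}

\begin{proof}
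After dividing by $c$ and using the Chinese remainder theorem, it is enough to
prove the bound $O(p^{-j\delta})$ when $m=p^j$ and $c=1$. In one variable this
is well known, with $\delta$ the reciprocal of the degree~\cite{Kon}. In
general, regard $G$ as a polynomial in its last variable and choose a
coefficient which is nonzero modulo $p$. By induction, that coefficient is
divisible by $p^{\lceil j/2\rceil}$ at a proportion $O(p^{-j\delta})$ of
points. At the other points we apply the one-variable bound to a modulus which
is at least $p^{j/2}$.
\end{proof}

\section{Van der Corput Bounds}

We use the $q$-analogue of van der Corput's method, due to
Heath-Brown~\cite{HB} and Graham and Ringrose~\cite{GR}. Estimates close to
Lemma~\ref{lem:short} appear in the work of Chang~\cite{Chang} and of Cochrane,
Granville and Zheng~\cite{CGZ}. We give a proof, since we need arbitrary prime
power factors and uniformity in the coefficients.

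For $\omega\in\{0,1\}^s$ let $|\omega|=\omega_1+\dots+\omega_s$. In
$\Z[X,h_1,\dots,h_s]$ we have
\begin{equation}\label{eq:cube}
\prod_{|\omega|\text{ even}}(X+\omega\cdot\bh)\equiv
\prod_{|\omega|\text{ odd}}(X+\omega\cdot\bh)\pmod{h_1\cdots h_s},
\end{equation}
because the two sides agree when any $h_i$ is zero. Note also that a divisor of
$q$ with no prime factor above $Y$ is a product of $O(1)$ integers, each at
most $Yq^{\eta}$.

\begin{lemma}\label{lem:diff}
Let $s=O(1)$, let $m_1,\dots,m_s\le Y$ be positive integers, and let $\psi$ be
a character whose modulus divides $m_1\cdots m_s$. Let $\Psi(v)$ be a product
of factors of the form $\psi(Av+B)$ or $\overline\psi(Av+B)$, with $A,B\in\Z$,
and let $|\Phi|\le1$. For any interval $I$ and integer $T\ge2$,
$$\Bigl|\E_{v\in I}\Psi(v)\Phi(v)\Bigr|^{2^s}\ll\frac{YT}{|I|}+\frac1T
+\E_{0<|t_1|,\dots,|t_s|<T}\Bigl|\E_{v\in I}\partial_{\bh}\Phi(v)\Bigr|,$$
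where $h_i=m_it_i$.
\end{lemma}

\begin{proof}
Replace $v$ by $v+\sum m_it_i$ and average over $\bt\in[1,T]^s$, with an error
$O(YT/|I|)$. We claim that, for fixed $v$, the function $\Psi(v+\sum m_it_i)$
is a product of functions bounded by $1$, each independent of some $t_i$.

It suffices to consider one linear form and the component $\psi_p$ of $\psi$ at
one prime $p$. Relabel so that $p\mid m_i$ exactly for $i\le j$. The factor in
question is $\psi_p(x+\sum_{i\le j}Am_it_i)$, with $x$ independent of
$t_1,\dots,t_j$. By~\eqref{eq:cube} it is the product of the values
$\psi_p(x+\sum_{i\le j}\omega_iAm_it_i)$ or their conjugates, over
$\omega\ne(1,\dots,1)$. (If $p\mid x$, all these values vanish.) This proves
the claim.

One application of the Cauchy--Schwarz inequality for each $t_i$ now removes
these functions. It leaves
$$\E_{v\in I}\ \E_{\bt,\bt'\in[1,T]^s}
\partial_{m_1(t_1'-t_1)}\cdots\partial_{m_s(t_s'-t_s)}
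\Phi\Bigl(v+\sum m_it_i\Bigr).$$
Shift $v$ back, and estimate trivially the terms with some $t_i'=t_i$.
\end{proof}

\begin{lemma}\label{lem:short}
Let $A_1,A_2$ be integers and $\Delta=A_1(A_1-A_2)$. For any interval $I$,
$$\sum_{v\in I}\chi(A_1v+a)\overline\chi(A_2v+a)
\ll(\Delta,q)^{1/2}|I|q^{-\delta}+Qq^{5\eta}.$$
\end{lemma}

\begin{proof}
Assume that $|I|\ge Qq^{5\eta}$. By interpolation with the trivial bound, it is
enough to bound the average over $I$ by $O((\Delta,q)^{O(1)}q^{-\delta})$. Put
$\ell_i(X)=A_iX+a$, $F=\ell_1/\ell_2$ and
$$F_j(X)=\prod_{\omega\in\{0,1\}^j}F(X+\omega\cdot\bh)^{(-1)^{j-|\omega|}}.$$
By~\eqref{eq:cube} we have
\begin{equation}\label{eq:Fj}
F_j=1+h_1\cdots h_jH_j,
\end{equation}
where $H_j$ is an integer polynomial in $X$ and $\bh$ divided by a product of
forms $\ell_i(X+\omega\cdot\bh)$. By Taylor's formula, at $\bh=0$ the function
$H_j$ reduces to
\begin{equation}\label{eq:logder}
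(\log F)^{(j)}=\pm(j-1)!\left((A_1/\ell_1)^j-(A_2/\ell_2)^j\right).
\end{equation}
In each of the following cases we choose $m\mid q$ and apply
Lemma~\ref{lem:diff} with $\psi=\chi_m'$, $\Phi=\chi_m(F)$, $Y=Qq^{2\eta}$ and
$T=\lceil q^{2\eta}\rceil$.

\medskip
\emph{Case 1: the radical of $q$ is at least $q^{\eta}$.}
Let $m=P_1$ if $P_1\ge q^{\eta}$. Otherwise let $m$ be a squarefree divisor of
$q$ in $[q^{\eta},q^{2\eta}]$. In either case we can write $q=mm_1\cdots m_s$
with $m_i\le Y$.

Let $p\mid m$ and $p^{\gamma}\,\|\,q$. We claim that $\partial_{\bh}\chi_p(F)$
has period $p$, and that it is a Weil function if $p$ is large and
$p\nmid\Delta t_1\cdots t_s$. For such $p$, the form $\ell_1$ has a root modulo
$p$ which is not a root of $\ell_2$. So for $\gamma=1$ the claim follows from
Lemma~\ref{lem:weil}. For $\gamma\ge2$, relabel so that $p\mid m_i$ exactly for
$i\le j$. Then $p^{\gamma-1}\,\|\,m_1\cdots m_j$, and~\eqref{eq:Fj} gives
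$$\partial_{h_1}\cdots\partial_{h_j}\chi_p(F(v))
=e_p\left(ct_1\cdots t_j(\log F)^{(j)}(v)\right),\qquad p\nmid c,$$
if $p\nmid\ell_1(v)\ell_2(v)$; otherwise the left side is zero.
By~\eqref{eq:logder} the phase has a pole. Lemma~\ref{lem:weil} deals with the
remaining differences, and the claim follows.

Completing the sum and using the Chinese remainder theorem, we obtain
$$\Bigl|\E_{v\in I}\partial_{\bh}\Phi(v)\Bigr|
\le\left(\frac{m^{1/2}}{|I|}+\frac1{m^{1/2}}\right)
(m,\Delta t_1\cdots t_s)^{1/2}q^{o(1)}.$$
This suffices, since $q^{\eta/2}\le m^{1/2}\le Qq^{\eta}$ and $(m,t_i)$ has
mean value $q^{o(1)}$.

\medskip
\emph{Case 2: the radical of $q$ is less than $q^{\eta}$.}
Now $q$ has a square divisor exceeding $q^{1-\eta}$. So we can write
$q=m^2m_1\cdots m_s$ with $q^{\eta}\le m\le q^{2\eta}$ and $m_i\le Y$. Since
$\chi$ is primitive, $\chi_m(1+xq/m)=e_m(cx)$ with $(c,m)=1$.

If all $\ell_i(v+\omega\cdot\bh)$ are coprime to $m$, then~\eqref{eq:Fj} gives
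$$\partial_{\bh}\Phi(v+mz)=\partial_{\bh}\Phi(v)\,
e_m\left(cz\,t_1\cdots t_s\,H_s'(v)/F_s(v)\right).$$
Otherwise $\partial_{\bh}\Phi(v+mz)=0$ for all $z$. Hence $\partial_{\bh}\Phi$
has period $m^2$, and its sum over $z\bmod m$ vanishes unless
$m\mid t_1\cdots t_sG(v,\bh)$, where
$$G=\frac{F_s'}{h_1\cdots h_sF_s}\prod_{i,\omega}\ell_i(X+\omega\cdot\bh).$$
This is a polynomial with integer coefficients, since $F_s'/F_s$ vanishes when
any $h_i$ does. By~\eqref{eq:logder},
$$G(X,0)=\pm s!\,(\ell_1\ell_2)^{2^s-s-1}
\left((A_1\ell_2)^{s+1}-(A_2\ell_1)^{s+1}\right).$$
The last factor, regarded as a binary form, takes the value $(a\Delta)^{s+1}$
at $(-a,A_1)$. Thus any common divisor of $m$ and the coefficients of $G(X,0)$
divides $s!\Delta^{s+1}$.

Since $T\ge m$, we may apply Lemma~\ref{lem:roots} in the variables $v,\bt$. It
shows that $m\mid t_1\cdots t_sG(v,\bh)$ for a proportion
$O((\Delta,q)^{O(1)}q^{-\delta})$ of all $(v,\bt)$. An incomplete period
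contributes $O(m^2/|I|)=O(q^{-\eta})$, and the proof is complete.
\end{proof}

\section{Burgess Bounds}

We estimate $\SI(L)$ by the method of Burgess~\cite{Burg1}. We keep the
average over $d$, in the manner of Friedlander and Iwaniec~\cite{FI}.

\subsection{Reduction to a mean value}

Let $\cU$ be the set of primes in $(U/2,U]$ which do not divide $q$.

\begin{lemma}\label{lem:count}
Let $m\mid q$, $1\le D\le q$ and $2\le U\le L\le q$. Let $E$ be the number of
solutions of
$$(n+ad^{-1})u^{-1}\equiv(n'+ad'^{-1})u'^{-1}\pmod m$$
with $d,d'\in[D,2D)$ coprime to $q$, with $n,n'\in[1,L]$ and with
$u,u'\in\cU$. Then
$$E\le(DLU)^2\left(\frac1{DLU}+\frac1m
+\min\left\{\frac1D,\frac D{Um}\right\}\right)q^{o(1)}.$$
\end{lemma}

\begin{proof}
The other variables determine $d'$ modulo $m$. This gives the bound with $1/D$
in place of the minimum.

For the other bound put
$$w=nu'-n'u,\qquad X=dd'w,\qquad Y=du-d'u'.$$
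Given $u,u',w$, there are $O((u,u')L/U)$ pairs $(n,n')$. The congruence says
that $(X,Y)$ lies in the lattice $\Gamma$ of determinant $m$ defined by
$X\equiv aY\pmod m$. It also lies in the box $\cB$ given by $|X|\le4D^2LU$ and
$|Y|\le2DU$. Let $(X_0,Y_0)$ be a shortest nonzero vector of $\Gamma$ in the
norm with unit ball $\cB$. We distinguish three kinds of solution.

If $w=0$, there are $O(LU)$ choices of $n,n',u,u'$. Each gives $O(D(1+D/m))$
choices of $d,d'$.

If $w\ne0$ and $(X,Y)$ is a multiple of $(X_0,Y_0)$, then
$0<|X_0|\le q^{O(1)}$. The equation $XY_0=YX_0$ shows that $d'\mid X_0du$, so
there are at most $DUq^{o(1)}$ triples $(d,u,d')$. For each $u'$ the value of
$w$ is determined modulo $m$. Since $\sum_{u'}(u,u')\ll U$, we get at most
$DLU(1+LU/m)q^{o(1)}$ solutions.

For the remaining solutions put $k=(d,d')(u,u')$. This is coprime to $m$ and
divides $X$ and $Y$. So $k^{-1}\cB$ contains the independent points $(X,Y)/k$
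and $(X_0,Y_0)$ of $\Gamma$. The number of points of $\Gamma$ in $k^{-1}\cB$ is
therefore bounded by a constant times its area divided by $m$, which is
$O(D^3LU^2/(mk^2))$. A point with $X\ne0$ determines $d,d',w$ up to $q^{o(1)}$
choices. There are then $O(1+U(d,d')/D)$ pairs $(u,u')$, and so at most
$k(1+U/D)(L/U)q^{o(1)}$ solutions. Summing over $k\le2DU$ gives at most
$$(DLU)^2\left(\frac D{Um}+\frac1m\right)q^{o(1)}$$
solutions. All three contributions are acceptable.
\end{proof}

\begin{lemma}\label{lem:amplify}
Let $m\mid q$, let $V$ and $r=O(1)$ be positive integers, and suppose that
$U=L/(Vq^{\eta})\ge q^{\eta}$. Suppose that for every $g\mid q$ with
$g\le q^{\eta}$,
\begin{equation}\label{eq:moment}
\sum_{x=1}^m\ \max_{z\equiv x\ (\mathrm{mod}\ m)}
\Bigl|\E_{1\le v\le V}\chi(z+gv)\Bigr|^{2r}\ll J.
\end{equation}
Suppose also that, with $D=N/L$,
\begin{equation}\label{eq:J}
J\left(\frac1{NU}+\frac1m+\min\left\{\frac1D,\frac D{Um}\right\}\right)
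\ll q^{-\eta/2}.
\end{equation}
Then $\SI(L)\ll Nq^{-\delta}$.
\end{lemma}

\begin{proof}
We detect $(n,q)=1$ by summing $\mu(g)$ over $g\mid(n,q)$. The terms with
$g>q^{\eta}$ contribute at most $Nq^{-\eta+o(1)}$. For $g\le q^{\eta}$ we
replace $n$ by $n+guv$ and average over $u\in\cU$ and $1\le v\le V$. This gives
$$\Biggl|\sum_{n\in I,\ g\mid n}\chi(dn+a)\Biggr|
\le\sum_{n\le L}\E_{u\in\cU}
\Bigl|\E_{v\le V}\chi\bigl((n+ad^{-1})u^{-1}+gv\bigr)\Bigr|+2UV.$$
Now sum over $d$, and let $\nu(x)$ count the triples $(d,n,u)$ with
$(n+ad^{-1})u^{-1}\equiv x\pmod m$. By H\"older's inequality the result is
$$\ll\frac1{\#\cU}\Bigl(\sum_x\nu(x)\Bigr)^{1-1/r}
\Bigl(J\sum_x\nu(x)^2\Bigr)^{1/(2r)}+Nq^{-\eta}.$$
Here $\#\cU\ge Uq^{-o(1)}$, $\sum\nu(x)\ll NU$ and $\sum\nu(x)^2=E$. The lemma
follows from Lemma~\ref{lem:count}.
\end{proof}

In checking~\eqref{eq:J} it is useful to note that the minimum is at most
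$(Um)^{-1/2}$.

\subsection{Removing the small primes}

\begin{lemma}\label{lem:Ia}
If $y\ge P_*$ and $L\ge q^{20\eta}y\max\{1,q_y^{1/2}/N\}$, then
$\SI(L)\ll Nq^{-\delta}$. In particular, this holds if
$L\ge q^{20\eta}\max\{P_*,q^{1/2}/N\}$.
\end{lemma}

\begin{proof}
The second statement follows from the first with $y=P_*$, since then
$q_y\le q/P_*^3$.

Let $m$ be the largest divisor of $q$ composed of primes greater than
$yq^{\eta}$. If $m=1$, then $L\ge Qq^{19\eta}$. We detect $(n,q)=1$ as above and
apply Lemma~\ref{lem:short} with $A_1=dg$ and $A_2=0$, which gives the result.

Otherwise $m$ is cube-free and $q^{\eta}<m\le q_y$. Write $q/m=m_1\cdots m_s$
with $m_i\le yq^{2\eta}$. Put $T=\lfloor q^{\eta}\rfloor$ and
$V=T\lceil yq^{3\eta}\rceil$, and divide $[1,V]$ into intervals $I$ of length
$T$. Lemma~\ref{lem:diff} with $\psi=\chi_m'$ gives
$$\Bigl|\E_{v\le V}\chi(z+gv)\Bigr|^{2^s}\ll q^{-\eta}
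+\E_{\bt}\E_{I}\Bigl|\E_{v\in I}(\partial_{g\bh}\chi_m)(z+gv)\Bigr|.$$
The right side depends only on $z$ modulo $m$, and each $gh_i$ is coprime to
$m$. Raise this to the power $2k$, where $k=\lceil1/\eta\rceil$, and sum over
$z\bmod m$. We are led to the complete sums
$$\sum_{z=1}^m\partial_{g\bh}\chi_m(f(z)),\qquad
f(X)=\prod_{i=1}^k\frac{X+gv_i}{X+gv_{k+i}},\qquad\bv\in I^{2k}.$$

Apart from a proportion $O(T^{-k})$ of the $\bv$, some value occurs exactly once
among the $v_i$. Then $f$ has a simple zero or pole modulo every $p\mid m$,
because $p>T$. If $p\,\|\,m$, the sum modulo $p$ is $O(p^{1/2})$ by
Lemma~\ref{lem:weil}. If $p^2\,\|\,m$, write $z=z_0+pz_1$. The sum over $z_1$
vanishes unless $z_0$ is a zero modulo $p$ of the iterated additive difference
of $f'/f$. That rational function has a pole, by the proof of
Lemma~\ref{lem:weil}. So it has $O(1)$ zeros, and the sum modulo $p^2$ is
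$O(p)$.

Since $m$ has $O(1)$ prime factors, \eqref{eq:moment} holds with $r=2^sk$ and
$J=m^{1/2}$. Finally $U\gg q^{15\eta}\max\{1,m^{1/2}/N\}$, which
gives~\eqref{eq:J}.
\end{proof}

\subsection{The case $r=3$}

Burgess~\cite{Burg3} proved that for any modulus $q$ and any positive integer
$V<q^{1/6}$,
\begin{equation}\label{eq:burgess}
\sum_{v_1,\dots,v_6=1}^V\Biggl|\sum_{x=1}^q\prod_{i=1}^3
\chi(x+v_i)\overline\chi(x+v_{3+i})\Biggr|\le V^3q^{1+o(1)};
\end{equation}
see also~\cite[Section~4.2]{Kerr1}.

\begin{lemma}\label{lem:Ib}
If $L\ge q^{20\eta}\max\{q^{1/6},q^{2/3}/N\}$, then $\SI(L)\ll Nq^{-\delta}$.
\end{lemma}

\begin{proof}
Take $m=q$, $r=3$ and $V=\lfloor q^{1/6-\eta}/2\rfloor$. By~\eqref{eq:burgess}
with $gV$ in place of $V$, we have~\eqref{eq:moment} with $J=q^{1/2+7\eta}$.
Since $U\ge q^{20\eta}\max\{1,q^{1/2}/N\}$, we also have~\eqref{eq:J}.
\end{proof}

\subsection{The cube of a large prime}

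Let $p$ be a large prime and $V=\lfloor p^{1/4}\rfloor$. For a vector $\bv$ with
$2r$ coordinates put
$$G_{\bv}(X)=\sum_{i=1}^r\left(\frac1{X+v_i}-\frac1{X+v_{r+i}}\right)
\in\F_p(X).$$
Let $Z(\bv)$ be the number of $x\in\F_p\setminus\{-v_1,\dots,-v_{2r}\}$ with
$G_{\bv}(x)=G_{\bv}'(x)=0$.

\begin{lemma}\label{lem:degenerate}
For some integer $r\ge4$ depending only on $\eta$, we have
$$\E_{\bv\in[1,V]^{2r}}Z(\bv)\ll p^{-1/2+\eta}.$$
\end{lemma}

\begin{proof}
For $\bt\in\F_p^2$ put $\phi_{\bt}(x)=e_p(t_1x^{-1}+t_2x^{-2})$, with
$\phi_{\bt}(0)=0$. By orthogonality,
\begin{equation}\label{eq:Z}
\E_{\bv}Z(\bv)=\frac1{p^2}\sum_{\bt,x}
\Bigl|\E_{v\le V}\phi_{\bt}(x+v)\Bigr|^{2r}.
\end{equation}
Put $T=\lfloor p^{\eta/2}\rfloor$, $k=\lceil4/\eta\rceil$ and
$\lambda=p^{-\eta/(20k)}$. Let $\cL$ be the set of $(\bt,x)$ for which the inner
average has absolute value at least $\lambda$. If $\lambda^{2r}\le p^{-3}$, the
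other terms contribute at most $p^{-2}$ to~\eqref{eq:Z}. So it suffices to
prove that $\#\cL\ll p^{3/2+\eta}$.

We first show that
\begin{equation}\label{eq:pairs}
\sum_{\bt}\sum_{z\ne z'}\Bigl|\E_{w\le T}\phi_{\bt}(z+w)
\overline{\phi_{\bt}(z'+w)}\Bigr|^{2k}\ll p^2.
\end{equation}
The left side is $p^2$ times the mean, over $\bw\in[1,T]^{2k}$, of the number
of solutions of
\begin{equation}\label{eq:system}
G_{\bw}(z)=G_{\bw}(z'),\qquad G_{\bw}'(z)=G_{\bw}'(z'),\qquad z\ne z',
\end{equation}
with $z,z'$ different from all the $-w_i$. We have $G_{\bw}=0$ for a proportion
$O(T^{-k})=O(p^{-2})$ of the $\bw$, which is acceptable.

Let $G_{\bw}\ne0$, and suppose that the first two equations
of~\eqref{eq:system} hold on an irreducible curve over $\overline{\F}_p$. Both
coordinates are nonconstant on it. Differentiating the first equation and using
the second gives $d(z-z')=0$. So $z-z'$ is a $p$th power in the function field
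of the curve. It has degree $O(1)$, so it is a constant $c$. The set of poles of
$G_{\bw}$ is then invariant under translation by $c$, which forces $c=0$. Thus
the diagonal is the only such curve. By B\'ezout's theorem, \eqref{eq:system}
has $O(1)$ solutions, and~\eqref{eq:pairs} follows.

Now let $U=\lambda^2V/(100T)$, and let $u$ run over the primes in $(U/2,U]$. For
$(\bt,x)\in\cL$ and $w\le T$ we have
$|\E_{v\le V}\phi_{\bt}(x+v+uw)|^2\ge\lambda^2/2$. Expand the square and average
over $u$ and $w$. We find that
$$\Bigl|\E_{w\le T}\phi_{\bt}(x+v+uw)\overline{\phi_{\bt}(x+v'+uw)}\Bigr|
\ge\frac{\lambda^2}4$$
for a proportion at least $\lambda^2/4$ of the triples $(u,v,v')$. We discard
the triples with $u\mid v-v'$, whose proportion is $O(1/U)=o(\lambda^2)$. Each
remaining triple gives a point
$$\left(\frac{t_1}u,\ \frac{t_2}{u^2},\ \frac{x+v}u,\ \frac{x+v'}u\right)
\in\F_p^4$$
at which the average in~\eqref{eq:pairs} has absolute value at least
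$\lambda^2/4$. There are $O(p^2\lambda^{-4k})$ such points.

Each point determines $(v-v')/u$ modulo $p$. Since $2UV<p$ and the fraction is
in lowest terms, it determines $u$ and $v-v'$, and hence also $\bt$ and $x+v$.
So it arises at most $V$ times. Therefore
$$\#\cL\cdot\frac{\lambda^2UV^2}{\log p}\ll Vp^2\lambda^{-4k},$$
and $\#\cL\ll p^2V^{-2}T\lambda^{-4k-4}\log p\ll p^{3/2+\eta}$.
\end{proof}

\begin{lemma}\label{lem:Ic}
Let $p>q^{1/4}$ be a prime with $p^3\mid q$. If $N/L\le p^{5/4}$ and
$$L\ge q^{20\eta}\max\{p^{1/4},\,qp^{-5/4}/N\},$$
then $\SI(L)\ll Nq^{-\delta}$.
\end{lemma}

\begin{proof}
We have $p^3\,\|\,q$, so $\chi_p(1+pz)=e_{p^2}(c(z-pz^2/2))$ with $p\nmid c$.
With $V$ and $r$ as in Lemma~\ref{lem:degenerate}, consider
$$C(\bv)=\sum_{x=1}^{p^3}\prod_{i=1}^r\chi_p(x+v_i)\overline\chi_p(x+v_{r+i}).$$
The terms $x=x_0+pz$ vanish if $x_0\equiv-v_i\pmod p$ for some $i$. Otherwise
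their sum has absolute value
$$\Biggl|\sum_{z=1}^{p^2}
e_{p^2}\left(c\left(zG_{\bv}(x_0)+pz^2G_{\bv}'(x_0)/2\right)\right)\Biggr|,$$
where $G_{\bv}(x_0)$ is evaluated modulo $p^2$. This is zero unless
$p\mid G_{\bv}(x_0)$. In that case it is $p^{3/2}$ unless also
$p\mid G_{\bv}'(x_0)$, and it is always at most $p^2$.

Apart from a proportion $O(V^{-r})=O(1/p)$ of the $\bv$, the function $G_{\bv}$
has $O(1)$ zeros modulo $p$. Hence, by Lemma~\ref{lem:degenerate},
$$\E_{\bv}|C(\bv)|\ll p^{3/2}+p^2\E_{\bv}Z(\bv)\ll p^{3/2+\eta}.$$

Take $m=q$ in~\eqref{eq:moment} and expand. We estimate the complete sums
modulo $q/p^3$ trivially, and replace $x$ by $gx$ in those modulo $p^3$. This
gives~\eqref{eq:moment} with $J=q^{1+\eta}p^{-3/2}$. We have
$U\ge q^{19\eta}\max\{1,qp^{-3/2}/N\}$ and $JD/q\le q^{\eta}p^{-1/4}$,
so~\eqref{eq:J} holds.
\end{proof}

\section{Bilinear Character Sums}

\subsection{General moduli}

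\begin{lemma}\label{lem:IIa}
If $q^{\eta}\le K\le N/(Qq^{6\eta})$, then $\SII(K)\ll Nq^{-\delta}$.
\end{lemma}

\begin{proof}
Let $W$ be as in~\eqref{eq:W}. By the Cauchy--Schwarz inequality and
Lemma~\ref{lem:short},
$$|W|^2\ll M^2K+M\sum_{k_1\ne k_2}
\left((k_1-k_2,q)^{1/2}Mq^{-\delta}+Qq^{5\eta}\right).$$
The mean value of $(k_1-k_2,q)$ is $q^{o(1)}$, and $M\ge Qq^{6\eta}$.
\end{proof}

\subsection{Moduli with two large prime factors}

The next lemma applies even when $N<P_2$. We allow $P_1=P_2$.

\begin{lemma}\label{lem:IIb}
Suppose that $P_2>q^{2/5}$ and that, for some $R$,
$$q^{\eta}\le R\le K,\qquad NR\ge P_2q^{\eta},\qquad
K^3RP_1^{1/2}q^{3\eta}\le N.$$
Then $\SII(K)\ll Nq^{-\delta}$.
\end{lemma}

\begin{proof}
Put $m=P_1P_2$. Then $q/m<q^{1/5}<P_1^{1/2}$, and $q/m$ is coprime to $m$. The
last hypothesis gives $2K<P_2$.

Divide the range of $k$ in~\eqref{eq:W} into $O(K/R)$ blocks of length at most
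$R$. By the Cauchy--Schwarz inequality,
$$|W|^2\ll\frac{N^2}R+\frac NR|\Sigma|,\qquad
\Sigma=\sum_{\bk}\beta_{k_1}\overline\beta_{k_2}
\sum_{n\in I_{\bk}}\chi(k_1n+a)\overline\chi(k_2n+a).$$
Here $\bk=(k_1,k_2)$ runs over the $O(KR)$ pairs of distinct integers coprime to
$q$ in a common block, and $I_{\bk}=I_{k_1}\cap I_{k_2}$. We must show that
$\Sigma\ll NRq^{-\delta}$.

\medskip
\emph{Removing one prime.} Put
$$\sigma=\frac{k_1k_2}{k_2-k_1},\qquad z=\sigma n+\frac{ak_2}{k_2-k_1}.$$
These are defined modulo $m$, and $\sigma$ is a unit. We have
$$z=\frac{k_2(k_1n+a)}{k_2-k_1},\qquad z-a=\frac{k_1(k_2n+a)}{k_2-k_1}.$$
Therefore
$$\chi(k_1n+a)\overline\chi(k_2n+a)
=\chi_m(k_1)\overline\chi_m(k_2)\,\kappa(z)\,\Psi_{\bk}(n),$$
where $\Psi_{\bk}(n)=\chi_m'(k_1n+a)\overline{\chi_m'}(k_2n+a)$, and where the
function $\kappa(z)=\chi_m(z)\overline\chi_m(z-a)$ does not depend on $\bk$.

We group the terms of $\Sigma$ by the class of $z$ modulo $P_2$ and apply the
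Cauchy--Schwarz inequality again. This gives
\begin{equation}\label{eq:Sigma}
|\Sigma|^2\le P_2\sum_{\bk,\bk'}|C(\bk,\bk')|,
\end{equation}
where
$$C(\bk,\bk')=\sum_{\substack{n\in I_{\bk},\ n'\in I_{\bk'}\\
z\equiv z'\ (\mathrm{mod}\ P_2)}}
\kappa(z)\overline{\kappa(z')}\,\Psi_{\bk}(n)\overline{\Psi_{\bk'}(n')}$$
and $\sigma',z'$ are formed from $\bk',n'$.

\medskip
\emph{Division into lines.} Write $\sigma/\sigma'=b/b'$ in lowest terms and put
$H=\max\{|b|,|b'|\}$. Then $H\le4K^2R$, so
\begin{equation}\label{eq:length}
M/H\gg P_1^{1/2}q^{3\eta}.
\end{equation}
Put $c=bn-b'n'$, so that $|c|\le2HM$. Then $z-z'$ differs from $(\sigma/b)c$ by
a constant, and $\sigma/b$ is a unit modulo $m$. Hence the condition
$z\equiv z'\pmod{P_2}$ allows $O(1+HM/P_2)$ values of $c$. Of these,
$O(1+HM/m)$ give $z\equiv z'\pmod m$.

For fixed $c$ the pairs $(n,n')$ are $(n_0+b'v,\,n_0'+bv)$, where $v$ runs over
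an interval $I$ with $|I|\ll M/H$. Along this line $z-z'$ is constant, and $z$
is an affine function of $v$ whose slope is a unit modulo $m$.

We estimate trivially the lines with $z\equiv z'\pmod m$. On any other line we
argue as follows.
\begin{itemize}
\item If $P_1\ne P_2$, the factor of $\kappa(z)\overline{\kappa(z')}$ at $P_2$
equals $1$, except at $O(1+|I|/P_2)$ points. The factor at $P_1$ is a Weil
function of $v$ by Lemma~\ref{lem:weil}, since $P_1\nmid z-z'$.
\item If $P_1=P_2=p$, then $z\equiv z'+pt\pmod{p^2}$ with $p\nmid t$. For
$z'\not\equiv0,a\pmod p$ we have
$$\kappa(z)\overline{\kappa(z')}
=e_p\left(c_0t\left(\frac1{z'}-\frac1{z'-a}\right)\right),\qquad p\nmid c_0,$$
which is again a Weil function of $v$.
\end{itemize}
Call this Weil function $\Phi$. To remove $\Psi_{\bk}\overline{\Psi_{\bk'}}$,
apply Lemma~\ref{lem:diff} with $s=1$, $m_1=q/m$, $Y=P_1^{1/2}$ and
$T=\lfloor q^{\eta}\rfloor$. Then complete the sums of $\partial_h\Phi$ and use
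Lemma~\ref{lem:weil}. If $|I|\ge P_1^{1/2}q^{2\eta}$, this bounds the sum over
the line by $O(|I|q^{-\delta})$. Shorter lines are estimated trivially.
By~\eqref{eq:length}, in both cases the sum is $O(MH^{-1}q^{-\delta})$. Thus
\begin{equation}\label{eq:C}
C(\bk,\bk')\ll\frac MH+\frac{M^2}{P_2}q^{-\delta}.
\end{equation}

\medskip
\emph{Summing over the slopes.} Since $1/\sigma'=1/k_1'-1/k_2'$, we have
$$\frac1{bk_1'}-\frac1{bk_2'}=\frac1{b'\sigma}.$$
Fix $\bk$ and $b'$, and write the right side as $x/y$ in lowest terms. Then
$$(y-xbk_1')(y+xbk_2')=y^2,$$
so there are at most $q^{o(1)}$ choices of $b$ and $\bk'$. Hence at most
$KRhq^{o(1)}$ pairs $(\bk,\bk')$ have $H\le h$, and
$\sum_{\bk,\bk'}H^{-1}\le KRq^{o(1)}$. By~\eqref{eq:Sigma} and~\eqref{eq:C},
$$|\Sigma|^2\ll P_2NRq^{o(1)}+(NR)^2q^{-\delta}.$$
Since $NR\ge P_2q^{\eta}$, the lemma follows.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:second}}

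Apply Lemma~\ref{lem:vaughan} with $K_0=q^{\eta}$ and $K_1=N/(Qq^{6\eta})$, and
use Lemma~\ref{lem:IIa}. We see that~\eqref{eq:main} holds if
$N\ge Qq^{7\eta}$ and
\begin{equation}\label{eq:need}
\SI(L)\ll Nq^{-\delta}\qquad\text{for}\qquad N/(Qq^{7\eta})\le L\le N.
\end{equation}
Under the hypothesis of Theorem~\ref{thm:second}, this follows from
Lemma~\ref{lem:Ia}. For $y=P_2$ we have $y\ge P_*$ and $q_y\le P_1\le Q^2$,
which gives the last statement of that theorem. This proves
Theorem~\ref{thm:second}.

Taking $y=P_*$ instead, we see that~\eqref{eq:main} holds for
\begin{equation}\label{eq:range}
N\ge q^{\varepsilon}\max\{P_*Q,\,q^{1/4}Q^{1/2}\}.
\end{equation}
We now assume the hypothesis of Theorem~\ref{thm:main}. In particular,
$N\ge q^{15/32+\varepsilon}$.

\subsection{Small prime factors, or a large cube}

If $Q\le q^{1/4}$, then $q^{1/6}Q\le q^{5/12}$ and $q^{2/3}Q\le q^{11/12}$. So
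Lemma~\ref{lem:Ib} gives~\eqref{eq:need}.

If $p=P_*>q^{1/4}$, then $q/p^3<p$, so that $Q=p$. We have
$p^{5/4}\le q^{5/12}$ and $qp^{-1/4}\le q^{15/16}$. In~\eqref{eq:need} we also
have $N/L\le pq^{7\eta}\le p^{5/4}$. So Lemma~\ref{lem:Ic}
gives~\eqref{eq:need}.

From now on we assume that $P_*\le q^{1/4}<Q$.

\subsection{One large prime factor}

Suppose that $Q=P_1^{1/2}$. Then $P_1>q^{1/2}$ and $P_*^3\le q/P_1$. Hence
$$P_*Q\le P_1^{1/6}q^{1/3},\qquad
q^{1/4}Q^{1/2}=(P_1q)^{1/4}\le P_1^{1/6}q^{1/3},$$
and~\eqref{eq:range} holds. If $q$ is cube-free, the maximum
in~\eqref{eq:range} is $(P_1q)^{1/4}$.

\subsection{Two large prime factors}

It remains to treat the case $Q=P_2$. Write
$$P_1=q^{\theta},\qquad P_2=q^{\beta},\qquad P_*=q^{\tau}.$$
Since $P_*<P_2$, we have $\beta\le\theta$ and $\theta+\beta+3\tau\le1$.

If $\beta\le13/32$, then $\tau+\beta\le(1+\beta)/3\le15/32$ and
$1/4+\beta/2<15/32$. So~\eqref{eq:range} holds.

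Let $13/32<\beta\le1/2$. Put $\rho=\max\{0,\beta-15/32\}$ and
$$K_0=R=q^{\rho+\eta},\qquad
K_1=\left(\frac N{RP_1^{1/2}q^{3\eta}}\right)^{1/3}.$$
Then $NR\ge P_2q^{\eta}$. So Lemma~\ref{lem:IIb} gives $\SII(K)\ll Nq^{-\delta}$
for $K_0\le K\le K_1$. Since $\varepsilon=100\eta$, we have
$$K_1/K_0\ge q^{\xi+31\eta},\qquad
3\xi=\frac{15}{32}-4\rho-\frac{\theta}2.$$
Considering separately $\beta\le15/32$ and $\beta\ge15/32$, we find that
\begin{align*}
4\rho+\frac{\theta}2&\le4\rho+\frac{1-\beta}2\le\frac38,\\
4\rho+\frac{\theta}2+3\tau&\le4\rho+1-\frac{3\beta}2\le\frac{25}{64}.
\end{align*}
The first inequality gives $\xi\ge1/32$, and the second gives $\xi\ge\tau$.
Therefore
$$K_1/K_0\ge q^{20\eta}\max\{P_*,q^{1/2}/N\},$$
and Lemma~\ref{lem:Ia} gives $\SI(L)\ll Nq^{-\delta}$ for $L\ge K_1/K_0$. Now
Lemma~\ref{lem:vaughan} gives~\eqref{eq:main}. This completes the proof of
Theorem~\ref{thm:main}.

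\end{document}
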